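# Eigenstate Thermalization Hypothesis for Random Local Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider many-body Hamiltonians on an arbitrary finite connected lattice of $q$-level sites, given by a sum of independent local GUE interactions. We prove the strong Eigenstate Thermalization Hypothesis as $q\to\infty$. Every eigenvector in the bulk gives the microcanonical expectation to every polynomial in the local terms, and all off-diagonal matrix elements in the bulk tend to zero. No translation invariance, weak coupling or mean-field component is assumed. We deduce equipartition of energy in individual eigenstates, and thermalization in time average from every initial state with energies in the bulk. For deterministic product observables and models with random on-site terms, we obtain the hypothesis on the whole spectrum and uniformly in the number of sites. The main step is a uniqueness theorem for eigenstates in a graph product of semicircular elements.

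## 1. Introduction

An isolated quantum system can reach equilibrium from every initial state only if its eigenstates already look thermal. The Eigenstate Thermalization Hypothesis (ETH) of Deutsch and Srednicki [16, 35] predicts this for generic interacting Hamiltonians. In its strong form it asserts that, for a physical observable $A$ and *all* eigenvectors $u_i$ with eigenvalues $\lambda_i$ in the bulk,
$$\langle u_i,Au_j\rangle=\delta_{ij}\,a(\lambda_i)+o(1),\tag{1.1}$$
where $a(E)$ is the microcanonical average of $A$. For Wigner matrices, Cipolloni, Erdős and Schröder proved (1.1) with the optimal rate [12]. Their functional central limit theorem [13] identifies the fluctuations after a small spectral average. A Wigner matrix, however, couples all degrees of freedom at once, whereas the hypothesis concerns systems in which only neighbours interact.

Does (1.1) hold when the interaction is local? We show that it does for
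$$H_q=\sum_{e\in\mathcal E}J_eh_e\qquad\text{on }(\mathbf C^q)^{\otimes V},\tag{1.2}$$
in the limit of large local dimension $q$. Here $h_e$ is a GUE matrix acting on the sites in $e\subset V$. For example, on a ring of any fixed length $L\ge3$ with $H_q=\sum_xh_{x,x+1}$, we obtain for every $\kappa>0$
$$\max_{i:\ |\lambda_i|\le(2-\kappa)\sqrt L}\Big|\langle u_i,h_{x,x+1}u_i\rangle-\frac{\lambda_i}{L}\Big|\longrightarrow0$$
in probability. This matrix has size $q^L$ and contains only $Lq^4$ random variables.

The critical observables are those built from the terms $h_e$ themselves, such as local energies and currents. If the lattice has two components, their energies are conserved separately and (1.1) fails. A proof must therefore use connectivity to exclude every conserved quantity other than the total energy. It must also exclude rare non-thermal eigenvectors, which normalized traces do not detect.

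We explain the mechanism. By the strong convergence theorem of [11], eigenvectors of $H_q$ give rise to eigenvectors of a limiting operator $H$ in some representation of a $C^*$-algebra. We show that at a bulk energy they all define the same state. In the limit, $h_e$ becomes $\ell_e+\ell_e^*$ for an isometry $\ell_e$, and
$$H-z=(D+J_e\ell_e^*)\,D^{-1}(D+J_e\ell_e),$$
where $D$ solves an operator-valued Dyson equation. This factorization splits an eigenvector into an incoming and an outgoing wave. The density of each wave is a fixed point of a completely positive map. Unlike in mean-field models, the self-energy is not comparable to a scalar, but connectivity makes the map irreducible. To show that a density exists at all, we follow a hypothetical bound state along a walk through the whole lattice.

Section 2 contains the results and a comparison with the literature. In Section 3 we analyse the Dyson equation. Section 4 proves the uniqueness theorem, and Section 5 transfers it to finite $q$. The properties of the bulk spectrum are established in Appendix A.

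### Notations and conventions

For a matrix $A$, the normalized trace is $\langle A\rangle$. Scalar products are linear in the second argument, and $\Im X=(X-X^*)/2\mathrm i$. In an algebra with a trace $\tau$ we set $\|a\|_2=\tau(a^*a)^{1/2}$. Representations are unital $*$-representations, and we omit their symbol. The semicircle law on $[-2,2]$ is $\rho_{\rm sc}$.

## 2. Main results

**Assumption 2.1.** The set $V$ of sites is finite. The *terms* $e\in\mathcal E$ form a finite family of at least two non-empty subsets covering $V$, with repetitions allowed. Write $e\sim f$ for different members that intersect. The graph $(\mathcal E,\sim)$ is connected, and $J_e>0$ for all $e$. The $h_e$ are independent GUE matrices on $(\mathbf C^q)^{\otimes e}$, normalized by $\mathbf E\langle h_e^2\rangle=1$ and tensored with the identity on the other sites.

Observables may also contain *probes*. These are further independent GUE matrices $h_o$, indexed by a finite family $\mathcal P$ of non-empty subsets of $V$, which do not appear in $H_q$.

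To describe the limit, let $\mathbb M$ be the monoid of words in the alphabet $\mathcal E\cup\mathcal P$, in which disjoint letters commute. On $\mathcal F=\ell^2(\mathbb M)$ define
$$\ell_e\delta_w=\delta_{ew},\qquad s_e=\ell_e+\ell_e^*,\qquad\tau(A)=\langle\mathbf 1,A\mathbf 1\rangle,$$
where $\mathbf 1$ is the basis vector of the empty word. The $s_e$ form a graph-independent semicircular family. The state $\tau$ is a faithful trace on the $C^*$-algebra $\mathcal A$ that they generate [7, 9]. Our random matrix input is that, for every non-commutative polynomial $P$,
$$\langle P(h)\rangle\to\tau(P(s)),\qquad\|P(h)\|\to\|P(s)\|\tag{2.1}$$
in probability as $q\to\infty$. The first limit is due to Charlesworth and Collins [10]. The second is the theorem on tensor GUE models of Chen, Garza-Vargas and van Handel [11], which builds on [29].

Set $H=\sum_{e\in\mathcal E}J_es_e$, $G(z)=(H-z)^{-1}$ and $m(z)=\tau(G(z))$. The *bulk* is the set where the density of states is positive:
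$$\mathfrak B:=\Big\{E\in\mathbf R:\ \liminf_{\eta\downarrow0}\Im m(E+\mathrm i\eta)>0\Big\}.$$

**Proposition 2.2.** The spectral measure of $H$ has a bounded density. The set $\mathfrak B$ is open, carries the entire measure, and is dense in the spectrum. It contains $(-2\Sigma,2\Sigma)$, where $\Sigma^2=\sum_eJ_e^2$.

### 2.1. Strong ETH in the bulk

Let $u_i$ be orthonormal eigenvectors of $H_q$ with eigenvalues $\lambda_i$. Denote the spectral projection onto $[E-\delta,E+\delta]$ by $\Pi_{E,\delta}$.

**Theorem 2.3 (Strong ETH).** Under Assumption 2.1, let $P$ be a non-commutative polynomial in the terms and probes, and let $A_q=P(h)$. The limit
$$a(E):=\lim_{\eta\downarrow0}\frac{\tau\big(P(s)\,\Im G(E+\mathrm i\eta)\big)}{\Im m(E+\mathrm i\eta)}$$
exists and is continuous on $\mathfrak B$. For every compact $I\subset\mathfrak B$,
$$\max_{i,j:\ \lambda_i,\lambda_j\in I}\big|\langle u_i,A_qu_j\rangle-\delta_{ij}a(\lambda_i)\big|\longrightarrow0\tag{2.2}$$
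in probability. More strongly, for every $\epsilon>0$ there is $\delta>0$, independent of $q$, such that with probability tending to one
$$\sup_{E,E'\in I}\big\|\Pi_{E,\delta}\,(A_q-a(E))\,\Pi_{E',\delta}\big\|\le\epsilon.\tag{2.3}$$
Both statements also hold for deterministic products $A_q=\bigotimes_{x\in V}O_x$ of Hermitian matrices with $\|O_x\|\le1$, with $a(E)$ replaced by $\langle A_q\rangle$.

We write $A_q(t)=e^{\mathrm itH_q}A_qe^{-\mathrm itH_q}$, and $\Pi_I$ for the spectral projection onto $I$.

**Corollary 2.4.** In the setting of Theorem 2.3 the following hold.

(a) *Equipartition.* If all $J_e=1$ and the automorphisms of $(\mathcal E,\sim)$ act transitively on $\mathcal E$, then (2.2) holds for $A_q=h_e$ with $a(E)=E/|\mathcal E|$.

(b) *Thermalization.* For every $\epsilon>0$ there is $T_0$, independent of $q$, such that with probability tending to one
$$\sup_{T\ge T_0}\Big\|\Pi_I\Big(\frac1T\int_0^TA_q(t)\,\mathrm dt-a(H_q)\Big)\Pi_I\Big\|\le\epsilon.$$

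Part (b) is a norm bound. It therefore covers every initial state in the range of $\Pi_I$, including states chosen after the disorder is known.

### 2.2. A bound uniform in the volume

**Theorem 2.5.** Fix $d\in\mathbf N$. In addition to Assumption 2.1, suppose that

- each term has at most $d$ sites, each site lies in at most $d$ terms, and $J_e\le d$;
- each singleton $\{x\}$ is a term with coupling at least $1/d$.

Let $O=\bigotimes_xO_x$ be a deterministic product as in Theorem 2.3, with at most $d$ factors different from the identity. For all $T,\epsilon>0$ there is $q_0=q_0(d,T,\epsilon)$, *independent of $V$*, such that for $q\ge q_0$, with probability at least $1-\epsilon$,
$$\sup_{\|\psi\|=\|\psi'\|=1}\frac1T\int_0^T\big|\langle\psi,(O(t)-\langle O\rangle)\psi'\rangle\big|\,\mathrm dt\le\frac{C_d}{\sqrt T}+\epsilon.\tag{2.4}$$
In particular, $\max_{i,j}|\langle u_i,Ou_j\rangle-\delta_{ij}\langle O\rangle|\to0$ in probability, over the whole spectrum and uniformly in the number of sites.

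### 2.3. Related earlier results and further remarks

For random matrices with independent or weakly dependent entries, ETH is known in great detail. Gaussian fluctuations of individual overlaps were proved in [3, 14], and more general mean-field ensembles were treated in [19, 20]. Quantum unique ergodicity for band matrices was obtained in [18, 21, 37]. All these ensembles have at least as many random variables as rows. Bao, Erdős and Schnelli [2] proved equipartition for sums of Wigner matrices, which corresponds to taking every $e$ equal to $V$.

For translation invariant local Hamiltonians, the *weak* ETH, which permits exceptional eigenvectors, is known in considerable generality [5, 25]. It holds even for integrable systems, while the strong form can fail for non-integrable ones [33]. Strong ETH for random local interactions was tested numerically in [36]. The spectral distribution of models of the form (1.2) at large $q$ was studied in [15, 30]. To our knowledge, Theorem 2.3 is the first proof of strong ETH for a generic nearest-neighbour many-body Hamiltonian with its local energies among the observables.

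Several ideas in the proof have predecessors. Unique eigenstates and the associated irreducible representations were studied for free groups in [23, 32]. The factorization of $H-z$ belongs to the theory of operator-valued semicircular elements [27, 34]. The Wold decomposition in Section 4.1 is that of [31], and Lemma 3.5 is a Perron–Frobenius argument in the spirit of [22]. The splitting into two waves resembles the non-backtracking eigenfunctions of [1]. Strong convergence was used for averaged quantum ergodicity on graphs in [6].

**Remark 2.6 (Scope).** Theorem 2.3 takes $q\to\infty$ on a fixed lattice, and its proof gives no rate. We do not obtain the conjectured error $q^{-|V|/2}$, its Gaussian law, or the thermodynamic limit at fixed $q$ for local energies. That theorem also makes no claim outside $\mathfrak B$. At a spectral edge, eigenvectors can partially localize even for deformed Wigner matrices [26].

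## 3. Dyson equation for partial traces of the resolvent

Until the end of Section 4 the alphabet is $\mathcal E$. For $F\subset\mathcal E$, let $\mathbb M_F$ be the words in the letters of $F$. Let $\mathcal A_F$ and $\mathcal T_F$ be the unital $C^*$-algebras generated by the $s_f$ and by the $\ell_f$, $f\in F$, respectively. We write
$$\mathcal T=\mathcal T_{\mathcal E},\qquad\hat e=\mathcal E\setminus\{e\},\qquad e^\perp=\{f:f\cap e=\emptyset\}.$$
The projection onto $\ell^2(\mathbb M_F)=\overline{\mathcal A_F\mathbf 1}$ induces a trace preserving conditional expectation $\mathbb E_F:\mathcal A\to\mathcal A_F$ [9]. We have $\mathbb E_F\mathbb E_{F'}=\mathbb E_{F\cap F'}$ and $\mathbb E_\emptyset=\tau$.

The $\ell_e$ are isometries. They satisfy $\ell_e^*\ell_f=0$ if $e\sim f$, and $\ell_e$ commutes with $\ell_f$ and $\ell_f^*$ if $f\in e^\perp$. Moreover,
$$\ell_e^*a\ell_e=\mathbb E_{e^\perp}a\quad(a\in\mathcal A_{\hat e}),\qquad\ell_e^*a\ell_f=0\quad(e\sim f,\ a\in\mathcal A_{\hat e\cap\hat f}).\tag{3.1}$$
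For the first identity, write $\ell_e\mathcal F=\bigoplus_u\ell^2(\mathbb M_{e^\perp}eu)$, where $u$ runs over words that cannot begin with a letter of $e^\perp$. Each $\delta_{eu}$ is annihilated by all $\ell_f^*$ with $f\ne e$. These vectors therefore generate orthogonal copies of $\ell^2(\mathbb M_{\hat e})$. In each copy, the compression of $a$ to $\ell^2(\mathbb M_{e^\perp})$ is $\mathbb E_{e^\perp}a$. The second identity follows by expanding $a$ in monomials $\ell_v\ell_w^*$.

By repeated use of (3.1), every polynomial $A$ in the $s_f$ has a *normal ordering with respect to $e$*:
$$A=\sum_jX_j^*Y_j,\qquad X_j,Y_j\ \text{products of copies of }\ell_e^*\text{ and elements of }\mathcal A_{\hat e}.\tag{3.2}$$

### 3.1. A priori bounds

Set $g_e(z)=\mathbb E_{e^\perp}G(z)$. This is the analogue of the normalized partial trace of the resolvent over the sites of $e$.

**Lemma 3.1.** Let $C=\{e\}$, or $C=\{e,f\}$ with $e\sim f$. For $z\notin\mathbf R$ put
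$$M=\mathbb E_{\mathcal E\setminus C}G,\qquad\ell=\sum_{k\in C}J_k\ell_k,\qquad D=\sum_{k\notin C}J_ks_k-z-\sum_{k\in C}J_k^2g_k.$$
Then $M=D^{-1}$ and
$$H-z=(D+\ell^*)M(D+\ell),\qquad(D+\ell)G\mathbf 1=\mathbf 1.\tag{3.3}$$

*Proof.* For large $|\Im z|$, the contraction principle gives a small solution $\widetilde M\in\mathcal A_{\mathcal E\setminus C}$ of
$$\widetilde M^{-1}=\sum_{k\notin C}J_ks_k-z-\ell^*\widetilde M\ell.$$
Here $\ell^*\widetilde M\ell=\sum_{k\in C}J_k^2\mathbb E_{k^\perp}\widetilde M$ by (3.1). Multiplying out gives the factorization in (3.3) for $\widetilde M$. Since $\ell^*\widetilde M\mathbf 1=0$, it follows that
$$G\mathbf 1=\sum_{n\ge0}(-\widetilde M\ell)^n\widetilde M\mathbf 1.\tag{3.4}$$
Only the term $n=0$ is free of letters from $C$, so $\widetilde M=M$. All identities extend by analyticity. ∎

Whenever a single term $e$ is fixed, we take $C=\{e\}$ and rescale $H$ so that $J_e=1$. For $\eta=\Im z>0$ we then abbreviate
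$$\mathbb E=\mathbb E_{e^\perp},\qquad g=g_e=\mathbb EM,\qquad H'=H-s_e,\qquad\Gamma=\eta+\Im g=-\Im D.$$
Since $\Im M=M\Gamma M^*=M^*\Gamma M$, we have
$$\mathbb E[M\Gamma M^*]=\mathbb E[M^*\Gamma M]=\Gamma-\eta.\tag{3.5}$$

**Lemma 3.2.** The map $\Phi(b)=\mathbb E[(\Re M)b(\Re M)+(\Im M)b(\Im M)]$ is a contraction on $L^2(\mathcal A_{e^\perp},\tau)$. Moreover,
$$\|\Re g\|\le1,\qquad\|\Im g\|\le1,\qquad\|M\|_2\le1.$$

*Proof.* The map $\Phi$ is completely positive, and $\Phi(\Gamma)\le\Gamma$ by (3.5). As $\Gamma\ge\eta$, all powers of $\Phi$ have norm at most $\|\Gamma\|/\eta$ on $\mathcal A_{e^\perp}$. On $L^2$, the map is bounded and self-adjoint, and it has bounded orbits on a dense set. Hence it is a contraction, and $\|M\|_2^2=\tau(\Phi(1))\le1$.

For $x\in\{\Re g,\Im g\}$ and $b\ge0$, the Schwarz inequality gives $xbx\le\Phi(b)$. Thus $x^{2k}\le\Phi^k(1)$ is bounded in $k$, and $\|x\|\le1$. ∎

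### 3.2. Boundary values and irreducibility

Fix a sequence $\eta_n\downarrow0$ and a free ultrafilter $\mathcal U$. Let $\mathcal N_F$ be the algebra of bounded sequences in $\mathcal A_F$, modulo those with $\lim_{\mathcal U}\|a_n\|_2=0$. This tracial ultrapower is a finite von Neumann algebra [8], and the conditional expectations act on it termwise. We use freely that the operators affiliated with a finite von Neumann algebra form a $*$-algebra containing its $L^p$ spaces.

**Lemma 3.3.** If $b\in\mathcal N_{e^\perp}$ and $[H,b]=\Delta b$ for some $\Delta\in\mathbf R$, then $b$ is a scalar.

*Proof.* Let $f\sim e$, so that $e^\perp\subset\hat f$. For $c\in\mathcal A_{\hat f}$, the vector $[s_f,c]\mathbf 1=\ell_fc\mathbf 1-c\ell_f\mathbf 1$ is orthogonal to $\ell^2(\mathbb M_{\hat f})$. By (3.1),
$$\|[H,c]-\Delta c\|_2^2\ge J_f^2\|[s_f,c]\|_2^2=2J_f^2\|c-\mathbb E_{f^\perp}c\|_2^2.$$
Hence $b\in\mathcal N_{f^\perp}$. By connectivity this holds for every $f$, and the product of all the $\mathbb E_{f^\perp}$ is $\tau$. ∎

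Fix $e$ and $E\in\mathfrak B$. A subscript $n$ indicates evaluation at $E+\mathrm i\eta_n$. From now on $g,D,\Gamma$ without subscript or spectral parameter denote the elements of the ultrapower defined by these sequences. Thus
$$D=H'-E-g,\qquad\Gamma=\Im g,\qquad\tau(\Gamma)>0.$$
Since $\|D_n^{-1}\|_2\le1$, the element $D$ has an inverse $M\in L^2(\mathcal N_{\hat e})$. We also have
$$\|M_n-(D_n^*D_n+\delta^2)^{-1}D_n^*\|_1\le\delta\,\|M_n\|_2^2\le\delta,$$
and the same bound for $M$. It follows that $\mathbb EM=g$. Taking imaginary parts gives (3.5) with $\eta=0$.

A *channel* is a pair $\alpha=(E,\pm)$ with $E\in\mathfrak B$. We assign $(D,M,g)$ to $(E,+)$, their adjoints to $(E,-)$, and $\Gamma$ to both. Given $k\in\{1,2\}$ distinct channels, let $\mathbf D,\mathbf M,\mathbf g,\boldsymbol\Gamma$ be the corresponding diagonal $k\times k$ matrices. The map $\mathbb E$ acts entrywise, and $\tau$ is extended by the normalized matrix trace.

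**Lemma 3.4 (Irreducibility).** Let $p$ be a projection in $M_k(\mathcal N_{e^\perp})$ with $(1-p)\mathbf Mp=0$. Then $p$ is diagonal with entries in $\{0,1\}$. In particular, $\Gamma$ is injective at every $E\in\mathfrak B$.

*Proof.* Applying $\mathbb E$ gives $(1-p)\mathbf gp=0$. The range projection of $\mathbf Mp$ lies below $p$ and is equivalent to $p$, so it equals $p$ by finiteness. Therefore $(1-p)\mathbf D\mathbf Mp=0$ implies $(1-p)\mathbf Dp=0$.

The matrix $\mathbf D+\mathbf g=\operatorname{diag}(H'-E_\alpha)$ is self-adjoint, so it commutes with $p$. The entries of $p$ also commute with $s_e$, and we obtain
$$[H,p_{\alpha\beta}]=(E_\alpha-E_\beta)p_{\alpha\beta}.$$
By Lemma 3.3 these entries are scalars. If $p$ were not diagonal, it would have rank one and the two energies would agree. Invariance of its range under $\operatorname{diag}(g,g^*)$ would then force $g=g^*$, contradicting $\tau(\Gamma)>0$.

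Now let $p$ be the kernel projection of $\Gamma$. Then $\tau(pM^*\Gamma Mp)=\tau(p\Gamma)=0$, so $(1-p)Mp=0$. Since $p\ne1$, we get $p=0$. ∎

**Lemma 3.5 (Fixed points).** Suppose that $0\le\rho\in L^1(M_k(\mathcal N_{\hat e}))$ and $\mathbf D\rho\mathbf D^*=\mathbb E\rho$. Then $\rho=\operatorname{diag}(c_\alpha M_\alpha\Gamma_\alpha M_\alpha^*)$ for some scalars $c_\alpha$.

*Proof.* Put $W=\boldsymbol\Gamma^{1/2}\mathbf M\boldsymbol\Gamma^{-1/2}$. For the spectral projections $p_\delta=1(\boldsymbol\Gamma>\delta)$, (3.5) gives $\mathbb E[p_\delta W^*Wp_\delta]=p_\delta$. Letting $\delta\downarrow0$, we find $W\in L^2$ and $\mathbb E[W^*W]=1$. Hence
$$\Psi(\sigma)=\mathbb E[W\sigma W^*]$$
is a positive trace preserving map on $L^1(M_k(\mathcal N_{e^\perp}))$. It fixes
$$\sigma=\boldsymbol\Gamma^{1/2}(\mathbb E\rho)\boldsymbol\Gamma^{1/2}-\operatorname{diag}(c_\alpha\Gamma_\alpha^2).$$
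Choose the $c_\alpha$ so that each diagonal entry of $\sigma$ has trace zero.

We have $\sigma=\Psi(\sigma_+)-\Psi(\sigma_-)$, and the traces of these two positive elements add up to $\|\sigma\|_1$. By uniqueness of the Jordan decomposition, $\Psi(\sigma_\pm)=\sigma_\pm$. The support projections $p_\pm$ of $\sigma_\pm$ therefore satisfy $(1-p_\pm)Wp_\pm=0$.

It follows that the range projection of $\boldsymbol\Gamma^{-1/2}p_\pm$ satisfies the hypothesis of Lemma 3.4. It is thus a diagonal scalar projection. It commutes with $\boldsymbol\Gamma$, and so equals $p_\pm$. Consequently $\tau(\sigma_\pm)=\pm\tau(p_\pm\sigma)=0$, that is, $\sigma=0$. The claim follows from $\rho=\mathbf M(\mathbb E\rho)\mathbf M^*$. ∎

## 4. Uniqueness of limiting eigenstates

**Theorem 4.1.** For $E\in\mathfrak B$ and $A\in\mathcal A$, with probes allowed, the limit
$$\omega_E(A)=\lim_{\eta\downarrow0}\frac{\tau(A\,\Im G(E+\mathrm i\eta))}{\Im m(E+\mathrm i\eta)}\tag{4.1}$$
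exists and is continuous in $E$. In any representation of $\mathcal A$, if $H\Omega=E\Omega$ and $H\Omega'=E'\Omega'$ with $E,E'\in\mathfrak B$, then
$$\langle\Omega,A\Omega'\rangle=\omega_E(A)\,\langle\Omega,\Omega'\rangle.\tag{4.2}$$

A representation of a $C^*$-subalgebra extends to the ambient algebra on a larger Hilbert space [17, 2.10.2]. We may therefore work in a representation of $\mathcal T$ on a Hilbert space $\mathcal H$. The operator identities of Section 3 remain valid there.

### 4.1. Absence of bound states

Call $\xi\in\mathcal H$ *$F$-normal* if $a_n\xi\to0$ for every bounded sequence $a_n\in\mathcal A_F$ with $\|a_n\|_2\to0$. Such vectors form a closed $\mathcal A_F$-invariant subspace, and each defines a normal functional on $\mathcal N_F$. By (3.1),
$$f\notin F\ \text{ and }\ \xi\text{ is }(F\cap f^\perp)\text{-normal}\quad\Longrightarrow\quad\ell_f\xi\text{ is }F\text{-normal}.\tag{4.3}$$

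For a closed $\mathcal T_{e^\perp}$-invariant subspace $\mathcal L$, define
$$\Lambda_e\mathcal L=\overline{\operatorname{span}}\{\ell_w\ell_e\xi:\ w\in\mathbb M_{\hat e},\ \xi\in\mathcal L\}.$$
For $f\ne e$, the commutation relations leave three possibilities:
$$\ell_f^*\ell_w\ell_e\xi=0,\qquad\text{or}\ \ \ell_{w'}\ell_e\xi\ \text{ with }|w'|<|w|,\qquad\text{or}\ \ \ell_w\ell_e\ell_f^*\xi\ \text{ with }f\in e^\perp.\tag{4.4}$$
Thus $\Lambda_e\mathcal L$ is $\mathcal T_{\hat e}$-invariant. In particular, $\Lambda_f$ can be applied to it when $f=e$ or $f\sim e$.

**Lemma 4.2.** If the walk $e_1\sim\dots\sim e_n$ visits every term, then all vectors in $\Lambda_{e_n}\cdots\Lambda_{e_1}\mathcal H$ are $\hat e_n$-normal.

*Proof.* Suppose that $e\notin F$ and that all vectors of $\mathcal L$ are $(F\cap e^\perp)$-normal. We show by induction on $|w|$ that $\ell_w\ell_e\xi$ is $F$-normal for all $\xi\in\mathcal L$. The case of the empty word is (4.3), and so is the addition of a letter $f\notin F$. To add $f\in F$, write $\ell_f=s_f-\ell_f^*$ and use (4.4). Hence all vectors of $\Lambda_e\mathcal L$ are $F$-normal.

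Now put $F_n=\hat e_n$ and $F_{j-1}=F_j\cap e_j^\perp$. Then $e_j\notin F_j$ and $F_0=\emptyset$. Every vector is $\emptyset$-normal, so the claim follows in $n$ steps. ∎

For a fixed $e$, the subspaces $\Lambda_e^n\mathcal H$ decrease with $n$. Their projections $P_n$ commute with $\mathcal T_{\hat e}$. Moreover, $\ell_e$ maps the $n$-th subspace into the next one, and $\ell_e^*$ maps the next one back into the $n$-th. Hence $P_{n+1}\ell_e=\ell_eP_n$, and $P^e_\infty=\lim_nP_n$ commutes with $\mathcal T$.

**Proposition 4.3.** Let $H\Omega=E\Omega$ with $E\in\mathfrak B$. For every $e$, we have $P_\infty^e\Omega=\Omega$, and $\Omega$ is $\hat e$-normal.

*Proof.* Say that $\psi\in\mathcal H$ is *$e$-bound* if
$$\frac1\eta\langle\psi,\Im g_e(E+\mathrm i\eta)\psi\rangle=\Big\langle\psi,\mathbb E_{e^\perp}\Big[\frac1{(H-E)^2+\eta^2}\Big]\psi\Big\rangle\tag{4.5}$$
is bounded in $\eta>0$. This expression increases as $\eta$ decreases.

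*Step 1: each $\psi=(P_n-P_{n+1})\Omega$ is $e$-bound.* Take $J_e=1$, and let $\widetilde H$ be the compression of $H$ to the range of $P_{n+1}$. The eigenvalue equation gives
$$(\widetilde H-E)P_{n+1}\Omega=-\ell\psi.$$
For large $\Im z$, put $\chi=\sum_{j\ge0}(-M(z)\ell)^jM(z)\ell\psi$. By (3.3), $(H-z)\chi=\ell\psi+g(z)\psi$. Since $P_{n+1}g(z)\psi=0$, we get $(\widetilde H-z)\chi=\ell\psi$. The summands with $j\ge1$ are orthogonal to $\ell\psi$, so
$$\langle\ell\psi,(\widetilde H-z)^{-1}\ell\psi\rangle=\langle\psi,g(z)\psi\rangle.$$
This identity extends to all $\Im z>0$. Thus (4.5) equals $\|(\widetilde H-E-\mathrm i\eta)^{-1}\ell\psi\|^2$, which is at most $\|\Omega\|^2$.

*Step 2: if $\psi\ne0$ is $e$-bound and $f\sim e$, then $\overline{\mathcal A_{\hat e}\ell_e\psi}$ contains a non-zero $f$-bound vector.* Use Lemma 3.1 with $C=\{e,f\}$, and set $\psi_\eta=M(E+\mathrm i\eta)\ell_e\psi$. Let $\mu$ be the spectral measure of $H$ for the positive functional $\langle\psi,\mathbb E_{e^\perp}[\,\cdot\,]\psi\rangle$. By hypothesis, $\int|x-E|^{-2}\mathrm d\mu<\infty$. By (3.1) and the Schwarz inequality for conditional expectations,
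$$\|\psi_\eta-\psi_{\eta'}\|^2\le\int\Big|\frac1{x-E-\mathrm i\eta}-\frac1{x-E-\mathrm i\eta'}\Big|^2\mathrm d\mu(x).$$
Hence $\psi_\eta$ converges to some $\psi'$ as $\eta\downarrow0$. The limit is non-zero, because $M(z)^{-1}=D(z)$ stays bounded by Lemma 3.2.

Since $\Im M(z)\ge J_f^2M(z)^*\,\Im g_f(z)\,M(z)$, we have
$$J_f^2\langle\psi_\eta,\Im g_f(E+\mathrm i\eta)\psi_\eta\rangle\le\langle\psi,\Im g_e(E+\mathrm i\eta)\psi\rangle\le C\eta.$$
By the monotonicity of (4.5), this implies $J_f^2\langle\psi_\eta,\Im g_f(E+\mathrm i\eta_0)\psi_\eta\rangle\le C\eta_0$ for all $\eta\le\eta_0$. Letting $\eta\downarrow0$ shows that $\psi'$ is $f$-bound.

*Step 3: conclusion.* If $P^e_\infty\Omega\ne\Omega$, Step 1 gives a non-zero $e$-bound vector. Choose a walk $e=e_1\sim\dots\sim e_n$ visiting every term, and a term $f\sim e_n$. Iterating Step 2 produces a non-zero $f$-bound vector in $\Lambda_{e_n}\cdots\Lambda_{e_1}\mathcal H$. By Lemma 4.2, it defines a non-zero positive normal functional on $\mathcal N_{f^\perp}$. This functional vanishes on the boundary value of $\Im g_f$, which is injective by Lemma 3.4. That is impossible, so $P^e_\infty\Omega=\Omega$.

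Finally, apply this conclusion in the subrepresentation $\mathcal H=\overline{\mathcal T\Omega}$. There $P_\infty^f=1$, and so $\Lambda_f\mathcal H=\mathcal H$, for every $f$. Lemma 4.2, for a walk ending at $e$, shows that $\Omega$ is $\hat e$-normal. ∎

### 4.2. Incoming and outgoing waves

Fix $e$ with $J_e=1$. The operator $\ell$ and all bounded sequences in $\mathcal A_{\hat e}$ act on the Hilbert space ultrapower $\mathcal H^{\mathcal U}$. Let $\mathcal K\subset\mathcal H^{\mathcal U}$ consist of the vectors $\xi$ for which $a\mapsto a\xi$ is continuous on bounded sets of sequences, with respect to the seminorm $\lim_{\mathcal U}\|a_n\|_2$.

The space $\mathcal K$ is closed and invariant under bounded sequences, and $\mathcal N:=\mathcal N_{\hat e}$ acts on it normally. It is invariant under $\ell$ by (3.1). If a positive bounded sequence $b$ is injective as an element of $\mathcal N$, then $b\mathcal K$ is dense in $\mathcal K$. Therefore
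$$\xi\in\mathcal H^{\mathcal U},\quad b\xi=0\quad\Longrightarrow\quad\xi\perp\mathcal K.\tag{4.6}$$

A *wave in the channel $\alpha$* is a vector $\xi\in\mathcal K$ with $(D_\alpha+\ell)\xi=0$. Let $\omega_E^{\mathcal U}$ be the state obtained by taking the limit in (4.1) along $\eta_n$ and $\mathcal U$.

**Lemma 4.4.** Let $\xi,\xi'$ be waves in different channels, the first at energy $E$. For all $A\in\mathcal A$,
$$\langle\xi,A\xi\rangle=\|\xi\|^2\omega_E^{\mathcal U}(A),\qquad\langle\xi,A\xi'\rangle=0.$$

*Proof.* Let $\rho$ be the density of the functional on $M_2(\mathcal N)$ defined by the vector $(\xi,\xi')$. The wave equations and (3.1) give $\mathbf D\rho\mathbf D^*=\mathbb E\rho$. By Lemma 3.5, $\mathcal N\xi\perp\mathcal N\xi'$, and the functional of $\xi$ on $\mathcal N$ is determined by its channel and its norm.

As $D_\alpha$ is injective, the vectors $aD_\alpha\xi$ with $a\in\mathcal N$ are dense in $\overline{\mathcal N\xi}$. On these vectors,
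$$\ell^*aD_\alpha\xi=-\ell^*a\ell\xi=-(\mathbb Ea)\xi.$$
Thus $\overline{\mathcal N\xi}$ is invariant under $\ell^*$, and the same holds for $\xi'$. Normal ordering (3.2) now gives $\langle\xi,A\xi'\rangle=0$.

For two unit waves $\xi,\zeta$ in the same channel, possibly in different representations, the unitary $a\xi\mapsto a\zeta$ intertwines both $\mathcal N$ and $\ell^*$. By (3.2) they define the same state on $\mathcal A$. To identify this state, consider
$$\zeta=\big(\sqrt{\eta_n}\,G(E\pm\mathrm i\eta_n)\mathbf 1\big)_n\in\mathcal F^{\mathcal U}.$$
Its functional on bounded sequences is $\lim_{\mathcal U}\tau(a_n\Im M_n)$, so $\|M_n\|_2\le1$ gives the required continuity. By (3.3), it is a wave in the channel $(E,\pm)$. For either sign, $\langle\zeta,A\zeta\rangle=\lim_{\mathcal U}\tau(A\Im G_n)$, and $\|\zeta\|^2=\tau(\Gamma)>0$. ∎

**Lemma 4.5.** A unit eigenvector $\Omega$ at an energy $E\in\mathfrak B$ is the sum of a wave in $(E,+)$ and a wave in $(E,-)$.

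*Proof.* By Proposition 4.3, $\Omega\in\mathcal K$. Define
$$x_n^-=\tfrac{\mathrm i}2\,\Gamma_n^{-1}(D_n+\ell)\Omega,\qquad x_n^+=-\tfrac{\mathrm i}2\,\Gamma_n^{-1}(D_n^*+\ell)\Omega.$$
Then $x_n^++x_n^-=\Omega$. We treat $x_n=x_n^-$; the other sign is symmetric. By (3.3),
$$(1+\ell^*M_n)\Gamma_nx_n=\tfrac12\eta_n\Omega.$$
Expanding the square and using (3.1) and (3.5), we obtain
$$\|\Gamma_n^{1/2}(1+M_n^*\ell)x_n\|^2+\eta_n\|x_n\|^2=2\Re\langle x_n,(1+\ell^*M_n)\Gamma_nx_n\rangle=\eta_n\Re\langle x_n,\Omega\rangle.$$
Hence $\|x_n\|\le1$, and $v_n=(D_n^*+\ell)x_n$ satisfies $\|\Gamma_n^{1/2}M_n^*v_n\|^2\le\eta_n$. Let $x,v\in\mathcal H^{\mathcal U}$ be the corresponding vectors.

We first show that $v\perp\mathcal K$. Put $b_n=(1+D_n^*\Gamma_n^{-1}D_n)^{-1/2}$. Since $\|b_nD_n^*\Gamma_n^{-1/2}\|\le1$, we have $bv=0$. By the min-max principle,
$$\tau\big(1(D_n^*\Gamma_n^{-1}D_n>t)\big)\le\tau\big(1(\Gamma_n<\|D_n\|^2/t)\big).$$
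The limit of the right-hand side along $\mathcal U$ tends to zero as $t\to\infty$, because $\Gamma$ is injective. So $b$ is injective in $\mathcal N$, and (4.6) applies.

Next, in $\mathcal H^{\mathcal U}$ write
$$x=\xi^-+\zeta,\qquad\xi^-=\lim_{\delta\downarrow0}(\Gamma+\delta)^{-1}\Gamma x,\qquad\Gamma\zeta=0.$$
Since $\Gamma x=\frac{\mathrm i}2(D+\ell)\Omega\in\mathcal K$, we have $\xi^-\in\mathcal K$. As $\ell$ commutes with $\Gamma$, both $\zeta$ and $\ell\zeta$ are orthogonal to $\mathcal K$ by (4.6). So is $D^*\zeta$. Projecting $v$ onto $\mathcal K$ therefore gives $(D^*+\ell)\xi^-=0$.

Finally, projecting $\Omega=x^++x^-$ onto $\mathcal K$ gives $\Omega=\xi^++\xi^-$. ∎

### 4.3. Proof of Theorem 4.1

First suppose that there are no probes. Lemmas 4.4 and 4.5 give $\langle\Omega,A\Omega\rangle=\|\Omega\|^2\omega_E^{\mathcal U}(A)$. They also give $\langle\Omega,A\Omega'\rangle=0$ when $E\ne E'$. Polarization treats the case $E=E'$.

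Every $E\in\mathfrak B$ lies in the spectrum of $H$. Extend evaluation at $E$ from $C^*(H)$ to a state of $\mathcal A$. Its GNS vector is an eigenvector, so this state equals $\omega_E^{\mathcal U}$ for every choice of $\eta_n$ and $\mathcal U$. Hence the limit (4.1) exists. If $E_j\to E$ in $\mathfrak B$, every weak-$*$ limit point of $\omega_{E_j}$ annihilates $(H-E)^2$, and thus equals $\omega_E$. This proves continuity.

Now enlarge the alphabet by the probes. The larger Fock space is a direct sum of copies of the smaller one under $\mathcal T_{\mathcal E}$, so the preceding results apply to this subalgebra. Let $o\in\mathcal P$, and choose a term $e$ that meets $o$.

By Proposition 4.3, for every $n$ the vector $\Omega$ lies in the closed span of the spaces $\ell_v\mathcal H$, where $v\in\mathbb M_{\mathcal E}$ contains $n$ letters $e$. For any word $w$ with $|w|<n$, we have $\ell_v^*\ell_w\ell_o=0$. Indeed, some $\ell_e^*$ cannot cancel against $w$, and $\ell_e^*\ell_o=0$. Therefore $\ell_o^*a\Omega=0$ for all $a\in\mathcal A_{\hat o}$, and likewise for $\Omega'$.

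Order a polynomial $A$ normally with respect to $o$. Only the part $A_0\in\mathcal A_{\hat o}$ containing neither $\ell_o$ nor $\ell_o^*$ contributes to $\langle\Omega,A\Omega'\rangle$. The same is true for vectors in $\ell^2(\mathbb M_{\hat o})$, so $A_0=\mathbb E_{\hat o}A$. Repeating this for every probe replaces $A$ by $\mathbb E_{\mathcal E}A$. This replacement does not change (4.1), and the proof is complete. ∎

## 5. Eigenstate thermalization: Proof of Theorems 2.3 and 2.5

### 5.1. Polynomial observables

Suppose that (2.3) fails for some $\epsilon>0$. Enumerate the polynomials with coefficients in $\mathbf Q+\mathrm i\mathbf Q$ as $R_1,R_2,\dots$. By (2.1), for every $k$ there are a dimension $q_k\ge k$ and a realization such that (2.3) fails with $\delta=1/k$, while
$$\|R_j(h)\|\le\|R_j(s)\|+1/k\qquad\text{for }j\le k.$$
These realizations define a representation of $\mathcal A$ on the ultraproduct of the spaces $(\mathbf C^{q_k})^{\otimes V}$.

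The unit vectors that witness the failure become eigenvectors $\Omega,\Omega'$ with energies $E,E'\in I$. By continuity of $a(E)=\omega_E(P(s))$, they satisfy
$$|\langle\Omega,(P(s)-a(E))\Omega'\rangle|\ge\epsilon.$$
This contradicts (4.2), so (2.3) holds. Taking $E=\lambda_i$ and $E'=\lambda_j$ gives (2.2).

### 5.2. Deterministic observables

Introduce one single-site probe $w_x$ for each $x$. Polynomial approximation extends (2.3) to products $\prod_x\varphi_x(w_x)$ with fixed continuous functions $\varphi_x$. For these products, $a(E)=\prod_x\int\varphi_x\,\mathrm d\rho_{\rm sc}$.

The law of $H_q$ is invariant under conjugation by products of single-site unitaries. We may thus rotate the ordered eigenbasis of $O_x$ onto that of $w_x$. Then $O_x=\varphi_x(w_x)$ for a random non-decreasing function $\varphi_x$ with values in $[-1,1]$.

For every $\epsilon>0$ there is a finite list of pairs of continuous functions
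$$-1\le\varphi^-\le\varphi^+\le1,\qquad\int(\varphi^+-\varphi^-)\,\mathrm d\rho_{\rm sc}\le\epsilon,$$
such that every non-decreasing function with values in $[-1,1]$ lies between the members of one pair. Choose such a pair for each $\varphi_x$, and set
$$B=\prod_x\varphi_x(w_x)-\prod_x\varphi_x^-(w_x),\qquad Z=\sum_x(\varphi_x^+-\varphi_x^-)(w_x).$$
All factors commute, so $|B|\le Z$. Consequently
$$|\langle\psi,B\psi'\rangle|\le\tfrac12\langle\psi,Z\psi\rangle+\tfrac12\langle\psi',Z\psi'\rangle,\qquad|\langle B\rangle|\le\langle Z\rangle.\tag{5.1}$$
Apply (2.1) and (2.3) to the finitely many possible observables $\prod_x\varphi_x^-(w_x)$ and $Z$. By (5.1), this gives (2.3) for $\bigotimes_xO_x$ with an error $O(|V|\epsilon)$. Since $\epsilon$ is arbitrary, Theorem 2.3 follows. ∎

*Proof of Corollary 2.4.* In (a), symmetry shows that $\omega_E(s_e)$ does not depend on $e$, and $\omega_E(H)=E$.

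For (b), cut $\mathbf R$ into consecutive intervals of length $\delta$. Let $\Pi_j$ be the spectral projections of their intersections with $I$. For small $\delta$, (2.3) and the continuity of $a$ give
$$\|\Pi_j(A_q-a(H_q))\Pi_l\|\le2\epsilon\qquad\text{for }|j-l|\le1.$$
The sum of these blocks has norm at most $6\epsilon$, and so does its time average. For $|j-l|\ge2$, the intervals are separated by at least $\delta$. Hence $\Pi_jA_q\Pi_l=[H_q,X]$ with $\|X\|\le\|A_q\|/\delta$, and the time average of this block has norm at most $2\|A_q\|/(\delta T)$. The number of blocks does not depend on $q$, so it suffices to take $T_0$ large. ∎

### 5.3. Proof of Theorem 2.5

We use the probes of Section 5.2 and first take $O=\prod_x\varphi_x(w_x)$, with fixed continuous functions $|\varphi_x|\le1$. We begin in the limiting algebra of a fixed finite system. By telescoping, the centred observable is a sum of at most $d$ elements
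$$A=\varphi(s_o)A',\qquad\int\varphi\,\mathrm d\rho_{\rm sc}=0,\qquad\|A\|\le2.$$
Here $o$ is the probe at some site $x$, and $A'$ commutes with $\ell_o$ and $\ell_o^*$. The compression of $\varphi(s_o)$ to $\ker\ell_o^*$ is $\int\varphi\,\mathrm d\rho_{\rm sc}=0$. For unit vectors we therefore have
$$|\langle\xi,A\xi'\rangle|\le2\|\ell_o^*\xi\|+2\|\ell_o^*\xi'\|.$$

Let $e=\{x\}$ be the on-site term. By (3.1) and Lemma 3.2,
$$\|\ell_o^*\,\Im G(z)\,\ell_o\|=\|\Im g_e(z)\|\le1/J_e\le d.$$
Kato's smoothness theorem [24] states that, for self-adjoint $H$ and bounded $K$,
$$\int_{\mathbf R}\|Ke^{-\mathrm itH}\xi\|^2\,\mathrm dt\le2\|\xi\|^2\sup_{\Im z>0}\|K\,\Im(H-z)^{-1}K^*\|.$$
Taking $K=\ell_o^*$ and using the Schwarz inequality, we obtain
$$\sup_{|c|\le1}\Big\|\frac1T\int_0^Tc(t)\,e^{\mathrm itH}Ae^{-\mathrm itH}\,\mathrm dt\Big\|\le4\sqrt{2d/T},\tag{5.2}$$
where $c$ runs over measurable functions. Connectivity was not used here.

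For fixed $T$, discretize time and the values of $c$, and approximate the exponentials and the $\varphi_x$ by polynomials. This reduces (5.2), to any desired accuracy, to finitely many polynomial norms. Thus (2.1) gives (2.4) for the fixed system.

To remove the dependence on $V$, let $O^{(R)}(t)$ be the evolution generated by the terms within graph distance $R$ of the support of $O$. Suppose that $\|h_e\|\le3$ for all terms within distance $R+1$. Duhamel's formula and the Lieb–Robinson bound [28] for the truncated evolution give
$$\sup_{0\le t\le T}\|O(t)-O^{(R)}(t)\|\le C_d\,e^{C_dT-R}.$$
Choose $R=R(d,T,\epsilon)$ to make this small. There are finitely many possible shapes of the truncated system, and its couplings can be replaced by points of a finite net. The resulting $q_0$ therefore does not depend on $V$.

For deterministic $O$, use the approximation of Section 5.2. Apply the bound just proved to $\prod_x\varphi_x^-(w_x)$ and to the summands of $Z$. Then integrate (5.1) along the evolved vectors $e^{-\mathrm itH_q}\psi$ and $e^{-\mathrm itH_q}\psi'$. This proves (2.4).

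For $\psi=u_i$ and $\psi'=u_j$, the integrand in (2.4) is constant in time. Letting first $q$ and then $T$ tend to infinity gives the last assertion. ∎

## Appendix A. The bulk spectrum: Proof of Proposition 2.2

Fix $e$ and normalize $J_e=1$. In this appendix $g=g(z)$ and $M=M(z)$, with $\eta=\Im z\in(0,1]$. Lemma 3.2 gives $\Im m=\tau(\Im g)\le1$, so the spectral measure has a bounded density. This density vanishes almost everywhere outside $\mathfrak B$. Hence $\mathfrak B$ has full measure, and it is dense in the spectrum because $\tau$ is faithful.

To prove openness, we use an operator-valued analogue of Biane's regularity estimate [4]. Put $y=1+g'(z)$ and $Y=\Im M$. Differentiating $M=D^{-1}$ gives $y-\mathbb E[MyM]=1$. By Lemma 3.2 and $\mathbb EY=\Im g$,
$$\Re\tau(y)=\|y\|_2^2-\tau(y^*\Phi(y))+2\tau(y^*YyY)\ge2\|Y^{1/2}yY^{1/2}\|_2^2\ge2|\tau(y\,\Im g)|^2.$$
Also $|\tau(y)|=|1+\tau(G^2)|\le1+1/\eta$. It follows that $k(z):=\tau((\Im g)^2)$ satisfies $|\nabla k|\le C\eta^{-1/2}$, and so extends continuously to the real axis. Since
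$$(\Im m)^2\le k\le\Im m,$$
we obtain $\mathfrak B=\{E:k(E)>0\}$, which is open. We also see that $\|\Im g_e(E+\mathrm i\eta)\|_2\to0$ as $\eta\downarrow0$ for every $e$, whenever $E\notin\mathfrak B$.

Finally, restore the original couplings. Formula (3.4) and analyticity give $\tau(s_eG)=-J_e\tau(g_e^2)$. Therefore
$$1+zm(z)+\sum_eJ_e^2\,\tau(g_e(z)^2)=0.$$
Let $E\notin\mathfrak B$ and $z=E+\mathrm i\eta$. Taking real parts and using $\tau((\Re g_e)^2)\ge(\Re m)^2$, we find
$$1+E\,\Re m+\Sigma^2(\Re m)^2\le o(1)\qquad\text{as }\eta\downarrow0.$$
The left-hand side is at least $1-E^2/(4\Sigma^2)$. Hence $|E|\ge2\Sigma$. ∎

## References

1. N. Anantharaman, M. Sabri, *Quantum ergodicity on graphs: from spectral to spatial delocalization*, Ann. of Math. 189 (2019).
2. Z. Bao, L. Erdős, K. Schnelli, *Equipartition principle for Wigner matrices*, Forum Math. Sigma 9 (2021).
3. L. Benigni, P. Lopatto, *Fluctuations in local quantum unique ergodicity for generalized Wigner matrices*, Comm. Math. Phys. 391 (2022).
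4. P. Biane, *On the free convolution with a semi-circular distribution*, Indiana Univ. Math. J. 46 (1997).
5. G. Biroli, C. Kollath, A. Läuchli, *Effect of rare fluctuations on the thermalization of isolated quantum systems*, Phys. Rev. Lett. 105 (2010).
6. C. Bordenave, C. Letrouit, M. Sabri, *Quantum mixing on large Schreier graphs*, preprint (2026).
7. M. Bożejko, R. Speicher, *Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces*, Math. Ann. 300 (1994).
8. N. Brown, N. Ozawa, *$C^*$-Algebras and Finite-Dimensional Approximations*, Amer. Math. Soc. (2008).
9. M. Caspers, P. Fima, *Graph products of operator algebras*, J. Noncommut. Geom. 11 (2017).
10. I. Charlesworth, B. Collins, *Matrix models for ε-free independence*, Arch. Math. 116 (2021).
11. C.-F. Chen, J. Garza-Vargas, R. van Handel, *A new approach to strong convergence II. The classical ensembles*, arXiv:2412.00593.
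12. G. Cipolloni, L. Erdős, D. Schröder, *Eigenstate thermalization hypothesis for Wigner matrices*, Comm. Math. Phys. 388 (2021).
13. G. Cipolloni, L. Erdős, D. Schröder, *Functional central limit theorems for Wigner matrices*, Ann. Appl. Probab. 33 (2023).
14. G. Cipolloni, L. Erdős, D. Schröder, *Normal fluctuation in quantum ergodicity for Wigner matrices*, Ann. Probab. 50 (2022).
15. B. Collins, Z. Yin, L. Zhao, P. Zhong, *The spectrum of local random Hamiltonians*, J. Phys. A 56 (2023).
16. J. M. Deutsch, *Quantum statistical mechanics in a closed system*, Phys. Rev. A 43 (1991).
17. J. Dixmier, *$C^*$-Algebras*, North-Holland (1977).
18. S. Dubova, F. Yang, H.-T. Yau, J. Yin, *Delocalization of non-mean-field random matrices in dimensions $d\ge3$*, arXiv:2507.20274.
19. L. Erdős, J. Henheik, V. Riabov, *Anomalous rate of eigenstate thermalisation at singularities of the density of states*, arXiv:2607.03546.
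20. L. Erdős, V. Riabov, *Eigenstate thermalization hypothesis for Wigner-type matrices*, Comm. Math. Phys. 405 (2024).
21. L. Erdős, V. Riabov, *The zigzag strategy for random band matrices*, arXiv:2506.06441.
22. D. Evans, R. Høegh-Krohn, *Spectral properties of positive maps on $C^*$-algebras*, J. London Math. Soc. 17 (1978).
23. A. Figà-Talamanca, T. Steger, *Harmonic analysis for anisotropic random walks on homogeneous trees*, Mem. Amer. Math. Soc. 110 (1994).
24. T. Kato, *Wave operators and similarity for some non-selfadjoint operators*, Math. Ann. 162 (1966).
25. J. Keating, N. Linden, H. Wells, *Spectra and eigenstates of spin chain Hamiltonians*, Comm. Math. Phys. 338 (2015).
26. J. O. Lee, K. Schnelli, *Extremal eigenvalues and eigenvectors of deformed Wigner matrices*, Probab. Theory Related Fields 164 (2016).
27. F. Lehner, *Computing norms of free operators with matrix coefficients*, Amer. J. Math. 121 (1999).
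28. E. Lieb, D. Robinson, *The finite group velocity of quantum spin systems*, Comm. Math. Phys. 28 (1972).
29. M. Magee, J. Thomas, *Strongly convergent unitary representations of right-angled Artin groups*, arXiv:2308.00863.
30. S. Morampudi, C. Laumann, *Many-body systems with random spatially local interactions*, Phys. Rev. B 100 (2019).
31. P. Muhly, B. Solel, *Tensor algebras, induced representations, and the Wold decomposition*, Canad. J. Math. 51 (1999).
32. W. Paschke, *Pure eigenstates for the sum of generators of the free group*, Pacific J. Math. 197 (2001).
33. N. Shiraishi, T. Mori, *Systematic construction of counterexamples to the eigenstate thermalization hypothesis*, Phys. Rev. Lett. 119 (2017).
34. D. Shlyakhtenko, *A-valued semicircular systems*, J. Funct. Anal. 166 (1999).
35. M. Srednicki, *Chaos and quantum thermalization*, Phys. Rev. E 50 (1994).
36. S. Sugimoto, R. Hamazaki, M. Ueda, *Test of the eigenstate thermalization hypothesis based on local random matrix theory*, Phys. Rev. Lett. 126 (2021).
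37. H.-T. Yau, J. Yin, *Delocalization of one-dimensional random band matrices*, arXiv:2501.01718.
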